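\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\1}{\mathbf{1}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{rem}{Remark}[section]

\title[Recurrence or localization for self-attracting walks]
{Recurrence or localization: a zero-one law for all vertex reinforced and self-attracting walks on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Vertex Reinforced Random Walk on $\Z$ with an arbitrary nondecreasing weight is either almost surely recurrent or almost surely confined to a finite set. In particular it is never transient. The same dichotomy holds for every symmetric self-attracting nearest neighbor walk, whatever the range of the interaction. We deduce sharp growth conditions for each alternative, with no regularity assumption on the weight. We also show that monotonicity is needed: changing one value of the constant weight can make the walk transient.
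MSC 2020 \emph{subject classifications.} 60K35, 60F20.
\end{abstract}

\section{Introduction}
Let $w=(w(n))_{n\ge 0}$ be a sequence of positive numbers. The Vertex Reinforced Random Walk (VRRW) with weight $w$ is the nearest neighbor process $(X_n)_{n\ge0}$ on $\Z$ which starts from $0$ and satisfies
\begin{equation}\label{VRRW}
\pp(X_{n+1}=X_n\pm1\mid \kF_n)=\frac{w(Z_n(X_n\pm1))}{w(Z_n(X_n+1))+w(Z_n(X_n-1))}.
\end{equation}
Here $\kF_n=\sigma(X_0,\dots,X_n)$ and $Z_n(y)=\#\{0\le k\le n: X_k=y\}$. We say that a trajectory is \emph{recurrent} if it visits every site infinitely often, that it is \emph{transient} if it visits every site finitely often, and that it \emph{localizes} if its range is finite.

The model goes back to Pemantle \cite{P}. For a linear weight, Pemantle and Volkov \cite{PV} proved that the walk localizes, and Tarr\`es \cite{T1,T2} that it ends up on five sites. Localization was later established for several other families of weights, by Basdevant, Schapira and Singh \cite{BSS,BSS2} and by Schapira \cite{Sch21}.

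Much less is known about walks that do not localize. Volkov \cite{V} ruled out localization for weights of order $n^\alpha$ with $\alpha<1$, and conjectured recurrence. For $\alpha<1/2$, Schapira \cite{Sch12} showed that the walk is either almost surely recurrent or almost surely transient. Recurrence was then proved by Chen and Kozma \cite{CK} for nondecreasing weights of order $n^\alpha$, and by Singh \cite{S} for nondecreasing weights with $w(n)=o(n^\alpha)$, still with $\alpha<1/2$. At the other end of the scale, \cite{BSS2} exhibits weights which are regularly varying of index $1$ and do not localize, and conjectures recurrence for them too.

Behind these conjectures lies a general expectation, expressed in the introduction of \cite{Sch12}: a reinforced walk which does not localize ought to be recurrent. For edge reinforcement this follows from a theorem of Davis \cite{Dav}. For the vertex reinforced jump process, transience was excluded by Collevecchio, Nguyen and Volkov \cite{CNV}. For the VRRW, we know of no result in the literature that excludes transience for a general nondecreasing weight. Our first result settles this problem.

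\begin{theo}\label{main}
Assume that $w$ is nondecreasing. Then either the VRRW is almost surely recurrent, or it almost surely localizes.
\end{theo}

Thus the walk cannot be transient, and the set of sites visited infinitely often cannot be a half-line. Moreover, localization with positive probability always implies almost sure localization, and every non-localization theorem becomes a recurrence theorem.

The proof does not use the particular form of \eqref{VRRW}, and we give it for a much larger class of walks. For a nearest neighbor path $X$, set
$$L_n(y):=\#\{k<n: X_k=y,\ X_{k+1}=y-1\},$$
$$R_n(y):=\#\{k<n: X_k=y,\ X_{k+1}=y+1\},$$
and $\Lambda_n(y):=(L_n(y),R_n(y))$. We order $\N^2$ coordinatewise. A \emph{rule} is a function $p$ with values in $[0,1]$, defined on the finitely supported maps $\lambda:\Z\to\N^2$. The walk with rule $p$ is the nearest neighbor process which starts from $0$ and satisfies
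$$\pp(X_{n+1}=X_n+1\mid\kF_n)=p\big(\Lambda_n(X_n+\cdot)\big).$$
We call the rule \emph{attractive} if $p(\lambda)\le p(\lambda')$ whenever
$$\lambda(0)=\lambda'(0),\qquad \lambda(y)\le\lambda'(y)\ \text{ for all }y>0,\qquad \lambda(y)\ge\lambda'(y)\ \text{ for all }y<0.$$
Note that $p$ may depend on $\lambda(0)$ in an arbitrary way. We call the rule \emph{symmetric} if $p(\check\lambda)=1-p(\lambda)$ for all $\lambda$, where $\check\lambda(y)$ is the pair $\lambda(-y)$ with its two coordinates exchanged.

\begin{theo}\label{general}
For any attractive rule, each of the events $\{\sup_n X_n=+\infty\}$ and $\{\inf_n X_n=-\infty\}$ has probability $0$ or $1$. If the rule is also symmetric, then exactly one of the following holds:
\begin{itemize}
\item[(a)] almost surely the walk is recurrent and $X_n/n\to0$;
\item[(b)] almost surely the walk localizes, and $\sup_n|X_n|$ has an exponential tail.
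\end{itemize}
\end{theo}

Since $Z_n(y)=L_n(y)+R_n(y)$ for $y\ne X_n$, a VRRW with nondecreasing weight has an attractive and symmetric rule. So Theorem \ref{general} contains Theorem \ref{main}. It also covers edge reinforcement with a nondecreasing weight, and interactions of infinite range. One example of the latter is the walk at $x$ whose odds of jumping to the right are $\exp\sum_{y\ge1}a_y(Z_n(x+y)-Z_n(x-y))$, for any coefficients $a_y\ge0$.

Our next result describes what the size of the weight says about the alternative that occurs.

\begin{theo}\label{growth}
Assume that $w$ is nondecreasing.
\begin{itemize}
\item[(i)] If $\liminf w(n)/n>0$, then the VRRW almost surely localizes.
\item[(ii)] If for every $\gamma<1$ one has $w(n)\le n\exp(-(\log n)^\gamma)$ for infinitely many $n$, then the VRRW is almost surely recurrent.
\end{itemize}
Furthermore:
\begin{itemize}
\item[(iii)] For any positive sequence $\varepsilon(n)\to0$, there is a nondecreasing weight with $w(n)\ge\varepsilon(n)n$ for all $n$, whose VRRW is almost surely recurrent.
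\end{itemize}
\end{theo}

Part (iii) shows that the lower bound in (i) cannot be weakened. Part (ii) is sharp as well: by \cite{BSS2}, for each $\gamma\in(0,1)$, a nondecreasing weight equal to $n\exp(-(\log n)^\gamma)$ for large $n$ localizes. Between the two regimes the answer depends on the regularity of $w$ and not only on its size, and we give no general criterion there.

\begin{rem}\emph{
Suppose that $w(n)=n/\ell(n)$ is nondecreasing, with $\ell$ slowly varying, eventually nondecreasing and unbounded. In \cite{BSS2} an explicit index $i_+(w)$ is defined, and it is proved that the walk localizes almost surely if $i_+(w)<\infty$, and with probability zero otherwise. By Theorem \ref{main}, the walk is therefore recurrent if and only if $i_+(w)=\infty$. This proves the recurrence conjectured there. Volkov's conjecture for nondecreasing weights is a special case of Theorem \ref{growth}(ii).}
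\end{rem}

Our last result shows that monotonicity cannot be removed from Theorem \ref{main}, nor from the theorems of \cite{CK,S}. It also shows that the transient alternative in the zero-one law of \cite{Sch12} does occur.

\begin{theo}\label{transient}
Let $w(1)=1/5$ and $w(n)=1$ for all $n\ne1$. Then the VRRW is almost surely transient.
\end{theo}

Let us explain where the proof of Theorem \ref{general} comes from. In \cite{Sch21}, localization is obtained by building a one-sided barrier for an auxiliary reflected walk, and carrying it over to the true walk through a monotone coupling. That coupling is due to Tarr\`es \cite{T2} and was developed in \cite{BSS,BSS2}. It compares walks with a common starting point and different clocks, boundaries or transition rules. We keep the rule fixed and move the starting point instead. It turns out that a site which is a barrier for the walk started at $s+1$ is also a barrier for the walk started at $s$. The existence of a barrier is then a translation invariant event, and ergodicity replaces all estimates on local times.

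Related ideas are known for other models. Holmes and Salisbury \cite{HS} compare walks driven by ordered stacks of arrows. Arrows and ergodicity give the zero-one law for excited random walks of Amir, Berger and Orenshtein \cite{ABO}; see also \cite{AO}, and \cite{OS} for dynamic environments. For an excited walk, the successive jumps out of a site can be fixed in advance, independently of the starting point. Here they depend on the whole trajectory, and what we have to show is that they depend monotonically on the starting point.

In Section 2 we set up the coupling and recall what we need about the VRRW. Sections 3 and 4 contain the proofs of Theorems \ref{general} and \ref{growth} respectively. Section 5 deals with the example of Theorem \ref{transient}.

\section{Notation and background}

\subsection{Walks started from all sites}
Fix a rule $p$, and let $U=(U(x,k))_{x\in\Z,\,k\ge0}$ be independent uniform variables on $(0,1)$. For $s\in\Z$ we define a walk $X^s$, with jump counts $\Lambda^s=(L^s,R^s)$, as follows. We set $X_0^s=s$. If $X^s_n=x$, we let $X^s_{n+1}=x+1$ when
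\begin{equation}\label{coupling}
U\big(x,L^s_n(x)+R^s_n(x)\big)\le p\big(\Lambda^s_n(x+\cdot)\big),
\end{equation}
and $X^s_{n+1}=x-1$ otherwise. At each step the walk reads a variable which it has not read before, and whose index is determined by its past. Hence $X^s-s$ is distributed as the walk with rule $p$. The different walks do not interact: they only share the variables $U$.

The shift $(\theta U)(x,k):=U(x+1,k)$ is measure preserving and ergodic, and
\begin{equation}\label{shift}
X^{s+1}(U)=1+X^s(\theta U).
\end{equation}
We write $\tau^s_b:=\inf\{n\ge0:X^s_n=b\}$, and drop the superscript for the walk started from $0$.

Finally, crossings of an edge alternate in direction. So any nearest neighbor path satisfies
\begin{equation}\label{flow}
R_n(y)-L_n(y+1)=\1\{X_n>y\}-\1\{X_0>y\}.
\end{equation}

\subsection{Tarr\`es's martingales}
Consider now a VRRW. For real $t\ge0$, put $w(t):=w(\lfloor t\rfloor)$ and $W(t):=\int_0^t du/w(u)$. As in \cite{T1,T2}, let
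$$Y_n^\pm(x):=\sum_{k=0}^{n-1}\frac{\1\{X_k=x,\ X_{k+1}=x\pm1\}}{w(Z_k(x\pm1))}.$$
By \eqref{VRRW}, the process $M_n(x):=Y_n^+(x)-Y_n^-(x)$ is a martingale for every $x$. This holds for any weight, monotone or not.

\subsection{Known criteria for localization}\label{known}
The following facts are used only for Theorem \ref{growth}(i). Let $\kR$ be the set of sites visited infinitely often, and assume that $w$ is nondecreasing. If $\sum_n1/w(n)<\infty$, then $|\kR|=2$ almost surely \cite[Proposition 4.1]{BSS}. Otherwise $W$ is a bijection of $\R_+$. We then set $H(x):=x+W^{-1}(W(x)+1)$, and there are two cases.
\begin{itemize}
\item If $\int_0^\infty dx/w(W^{-1}(W(x)+\alpha))<\infty$ for some $\alpha>0$, then $\pp(|\kR|=4)>0$ \cite[Theorem 1.1]{BSS}.
\item If there is no such $\alpha$, and if
\begin{equation}\label{J}
\int^\infty\frac{dx}{w\big(H^{-1}(W^{-1}(2W(x)))\big)}<\infty,
\end{equation}
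then $5\le|\kR|<\infty$ almost surely \cite[Theorem 1.2]{Sch21}.
\end{itemize}

\section{Proof of Theorem \ref{general}}
The three lemmas of this section are deterministic. We fix an attractive rule, a realization of $U$, and two sites $s\le s'$. We write $X,L,R,\Lambda$ for the quantities attached to $X^s$, and $X',L',R',\Lambda'$ for those attached to $X^{s'}$.

We compare the two walks at different times. A pair $(n,m)\in\N^2$ is \emph{crossed at $y$} if
$$L'_m(y)>L_n(y)\qquad\text{and}\qquad R'_m(y)<R_n(y).$$
It is \emph{good} if no pair $(i,j)$ with $i\le n$ and $j\le m$ is crossed at any site. The first lemma says that, for a good pair, an inequality at one site propagates to a whole half-line.

\begin{lem}\label{propagate}
Assume that $(n,m)$ is good and that $X'_m\le X_n$.
\begin{itemize}
\item[(i)] If $x\le X_n$ and $L'_m(x)\le L_n(x)$, then $\Lambda'_m(y)\le\Lambda_n(y)$ for all $y<x$.
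\item[(ii)] If $x\ge X'_m$ and $R'_m(x)\ge R_n(x)$, then $\Lambda'_m(y)\ge\Lambda_n(y)$ for all $y>x$.
\end{itemize}
\end{lem}

\begin{proof}
Apply \eqref{flow} to both walks and subtract. Since $s\le s'$ and $X'_m\le X_n$, we get for every $y$,
\begin{equation}\label{flow2}
R'_m(y)-R_n(y)\ \le\ L'_m(y+1)-L_n(y+1)-\1\{X'_m\le y<X_n\}.
\end{equation}

(i) By descending induction, it is enough to show that if $y<X_n$ and $L'_m(y+1)\le L_n(y+1)$, then $\Lambda'_m(y)\le\Lambda_n(y)$. For such a $y$, \eqref{flow2} gives
$$R'_m(y)\le R_n(y)-\1\{y\ge X'_m\},$$
so it remains to check that $L'_m(y)\le L_n(y)$.

If $y\ge X'_m$, then $R'_m(y)<R_n(y)$, and the claim holds because $(n,m)$ is not crossed at $y$. Suppose that $y<X'_m$. If $X'$ has not visited $y$ by time $m$, then $L'_m(y)=0$ and there is nothing to prove. Otherwise let $j<m$ be the time of its last visit. The step made at time $j$ is to the right, so
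$$L'_j(y)=L'_m(y)\qquad\text{and}\qquad R'_j(y)=R'_m(y)-1<R_n(y).$$
Since $(n,j)$ is not crossed at $y$, we get $L'_m(y)\le L_n(y)$.

(ii) By induction, it is enough to show that if $y>X'_m$ and $R'_m(y-1)\ge R_n(y-1)$, then $\Lambda'_m(y)\ge\Lambda_n(y)$. Now \eqref{flow2} at $y-1$ gives
$$L'_m(y)\ge L_n(y)+\1\{y\le X_n\},$$
and it remains to check that $R'_m(y)\ge R_n(y)$.

If $y\le X_n$, this holds because $(n,m)$ is not crossed at $y$. If $y>X_n$, then either $X$ has not visited $y$ by time $n$ and $R_n(y)=0$, or its last visit, at some time $i<n$, was followed by a step to the left. In the latter case $R_i(y)=R_n(y)$ and $L_i(y)=L_n(y)-1<L'_m(y)$. We conclude by using that $(i,m)$ is not crossed at $y$.
\end{proof}

The next lemma is the only place where the rule has to be attractive.

\begin{lem}\label{nocross}
Every pair $(n,m)$ is good.
\end{lem}

\begin{proof}
Suppose not, and choose a pair $(n,m)$, crossed at some site $y$, with $n+m$ minimal. Since $L'_m(y)>0$ and $R_n(y)>0$, we have $n,m\ge1$.

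The pair $(n,m-1)$ is not crossed at $y$, although $R'_{m-1}(y)<R_n(y)$. Hence $L'_{m-1}(y)\le L_n(y)<L'_m(y)$, which means that
$$X'_{m-1}=y,\qquad X'_m=y-1,\qquad L'_{m-1}(y)=L_n(y).$$
Likewise $(n-1,m)$ is not crossed at $y$, although $L'_m(y)>L_{n-1}(y)$. Hence $R_{n-1}(y)\le R'_m(y)<R_n(y)$, which means that
$$X_{n-1}=y,\qquad X_n=y+1,\qquad R_{n-1}(y)=R'_m(y).$$
Combining these facts, we obtain
$$\Lambda_{n-1}(y)=(L_n(y),R'_m(y))=\Lambda'_{m-1}(y).$$

By minimality the pair $(n-1,m-1)$ is good. Both parts of Lemma \ref{propagate} apply to it with $x=y$. They give $\Lambda'_{m-1}\le\Lambda_{n-1}$ on the left of $y$, and $\Lambda'_{m-1}\ge\Lambda_{n-1}$ on the right of $y$. As the rule is attractive,
$$p\big(\Lambda_{n-1}(y+\cdot)\big)\le p\big(\Lambda'_{m-1}(y+\cdot)\big).$$
Moreover the two walks have left $y$ the same number of times, so they read the same variable in \eqref{coupling}. Since $X$ jumps to the right, so does $X'$. This contradicts $X'_m=y-1$.
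\end{proof}

\begin{lem}\label{hit}
Let $s\le s'\le b$. If $\tau^s_b<\infty$, then $\tau^{s'}_b<\infty$, and
$$L^{s'}_{\tau^{s'}_b}(y)\le L^s_{\tau^s_b}(y)\qquad\text{for all }y\in\Z.$$
\end{lem}

\begin{proof}
Let $n=\tau^s_b$, and let $m$ be any integer with $0\le m\le\tau^{s'}_b$. Then $X'_m\le b=X_n$, and $L'_m(y)=0$ for all $y\ge b$. By Lemma \ref{nocross}, we can apply Lemma \ref{propagate}(i) with $x=b$. It shows that $L'_m(y)\le L_n(y)$ for all $y$.

In particular $X'$ makes at most $n$ steps to the left before time $m$, so that $b\ge X'_m\ge s'+m-2n$. This bounds $m$, hence $\tau^{s'}_b$ is finite. Taking $m=\tau^{s'}_b$ gives the inequality.
\end{proof}

\noindent We can now prove Theorem \ref{general}. Let $A_s:=\{\sup_nX^s_n=+\infty\}$. Lemma \ref{hit} shows that $A_0\subseteq A_1$, and \eqref{shift} that $A_1=\theta^{-1}A_0$. These two events have the same probability, so they coincide up to a null set. By ergodicity,
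$$\pp(A_0)\in\{0,1\}.$$
The process $-X$ is the walk with rule $\lambda\mapsto1-p(\check\lambda)$, which is again attractive. Thus $\{\inf_nX_n=-\infty\}$ also has probability $0$ or $1$.

Assume from now on that the rule is symmetric. Then $X$ and $-X$ have the same law, and the two probabilities are equal. If they equal $1$, the walk crosses every site infinitely often and is recurrent. If they equal $0$, it localizes. This already proves Theorem \ref{main}, and only the two quantitative statements are left.

Consider first the recurrent case. Fix $K\ge1$, and let $D_x$ be the number of jumps of $X^x$ from $x$ to $x-1$ before time $\tau^x_{x+K}$. For $0\le x\le b-K$, Lemma \ref{hit} gives
$$D_x\le L^x_{\tau^x_b}(x)\le L^0_{\tau^0_b}(x),$$
and therefore $\tau_b\ge\sum_{x=0}^{b-K}D_x$. By \eqref{shift} and the ergodic theorem, $\liminf_b\tau_b/b\ge\E[D_0]$ almost surely. By recurrence and monotone convergence, $\E[D_0]\to\infty$ as $K\to\infty$. Hence $\tau_b/b\to\infty$, which implies $\limsup X_n/n\le0$. By symmetry $X_n/n\to0$.

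In the localized case, choose $K$ such that $q:=\pp(\sup_n|X_n|<K)>0$, and let
$$B_j:=\big\{\sup_n|X^{2jK}_n-2jK|<K\big\},\qquad j\ge0.$$
The event $B_j$ has probability $q$, and depends only on the variables $U(x,\cdot)$ with $|x-2jK|<K$. These events are thus independent. By Lemma \ref{hit}, on $B_j$ the walk $X^0$ never reaches $(2j+1)K$. Consequently
$$\pp\big(\sup_nX_n\ge(2j+1)K\big)\le(1-q)^{j+1},$$
and by symmetry the proof is complete. \hfill$\square$

\begin{rem}\emph{
The three lemmas remain true if each site has its own attractive rule. If these rules form a stationary ergodic sequence independent of $U$, the shift acting on the rules and on $U$ together is still ergodic, and the zero-one laws hold under the annealed measure. For instance, Theorem \ref{main} remains valid when the sites carry i.i.d.\ nondecreasing weights, or i.i.d.\ initial local times.}
\end{rem}

\section{Proof of Theorem \ref{growth}}
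By Theorem \ref{main}, it is enough in each case to exclude one of the two alternatives. For (ii) and (iii) we use a domino argument in the spirit of \cite{V,Sch12}. The first step says that many crossings of an edge force many crossings of the next one.

\begin{lem}\label{domino}
Assume that $w$ is nondecreasing. Almost surely, for each $x\in\Z$ there is a finite $C_x\ge0$ such that
$$W(R_n(x))\ge\frac{R_n(x-1)}{4w(n)}-C_x\qquad\text{for all }n\ge1.$$
\end{lem}

\begin{proof}
Multiplying $w$ by a constant, we may assume that $w(0)=1$. We first check that $E_n:=\exp(Y_n^-(x)/4-Y_n^+(x))$ is a supermartingale. It only moves when $X_n=x$. In that case put $u=w(Z_n(x+1))\ge1$ and $v=w(Z_n(x-1))\ge1$. Since $e^{-t}\le1-t/2$ and $e^{t/4}\le1+t/2$ on $[0,1]$,
$$\frac{\E[E_{n+1}\mid\kF_n]}{E_n}=\frac{ue^{-1/u}+ve^{1/(4v)}}{u+v}\le1.$$
A positive supermartingale is almost surely bounded. So $Y_n^+(x)\ge Y_n^-(x)/4-C$ for all $n$, with some finite random $C$.

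Before the $j$-th jump from $x$ to $x+1$, the site $x+1$ has been visited at least $j-1$ times. Hence $Y_n^+(x)\le W(R_n(x))$. On the other hand, $Z_k(x-1)\le n$ for $k<n$. Together with \eqref{flow}, this gives
$$Y_n^-(x)\ge\frac{L_n(x)}{w(n)}\ge\frac{R_n(x-1)}{w(n)}-1,$$
and the lemma follows.
\end{proof}

This yields a deterministic necessary condition for localization.

\begin{lem}\label{chain}
Assume that $w$ is nondecreasing and that the VRRW almost surely localizes. Then there exist an integer $K\ge1$ and a constant $C\ge0$ with the following property. For every $n$ large enough, there are integers $r_0,\dots,r_K$ in $[0,n]$ such that $r_0\ge n/K$, $r_K=0$, and
\begin{equation}\label{rec}
W(r_j)\ge\frac{r_{j-1}}{4w(n)}-C\qquad\text{for }1\le j\le K.
\end{equation}
\end{lem}

\begin{proof}
Fix one trajectory which stays in some interval $[-k,k]$ and satisfies the conclusion of Lemma \ref{domino}. For $n\ge2k$, it makes $(n+X_n)/2\ge n/4$ steps to the right before time $n$. So there is an $x\in[-k,k-1]$ with $R_n(x)\ge n/(8k)$. It suffices to take $K=8k$, $r_j=R_n(x+j)$ and $C=\max_{|y|\le9k}C_y$.
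\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}(ii)]
Suppose that the walk localizes, and let $K$ and $C$ be given by Lemma \ref{chain}. Put $\eta:=1/(2K+3)$. By hypothesis there are arbitrarily large $N$ with $w(N)\le N\exp(-(\log N)^{1-\eta})$. For such an $N$ set $\delta:=\frac12(\log N)^{-\eta}$, so that $w(N)\le N^{1-2\delta}$.

Let $n\in\{1,\dots,N\}$ minimize $w(m)/m^{1-\delta}$ over this set. Then $w(n)/n^{1-\delta}\le N^{-\delta}$, and hence
\begin{equation}\label{small}
\frac{w(n)}n\le N^{-\delta}=\exp\Big(-\tfrac12(\log N)^{(2K+2)\eta}\Big).
\end{equation}
In particular $n\to\infty$ as $N\to\infty$, so Lemma \ref{chain} applies to $n$. Moreover $w(m)\ge w(n)(m/n)^{1-\delta}$ for $1\le m\le n$. Since $\sum_{m=1}^rm^{\delta-1}\le r^\delta/\delta$, we get for every integer $0\le r\le n$,
$$W(r)\le\frac1{w(0)}+\frac n{\delta w(n)}\Big(\frac rn\Big)^\delta.$$
Write $\rho_j:=r_j/n$ and $C':=C+1/w(0)$. Then \eqref{rec} and \eqref{small} give
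\begin{equation}\label{rho}
\rho_j^\delta\ge\delta\Big(\frac{\rho_{j-1}}4-C'N^{-\delta}\Big)\qquad\text{for }1\le j\le K.
\end{equation}

Note that $\delta^{-2K-1}=2^{2K+1}(\log N)^{(2K+1)\eta}$. In view of \eqref{small}, we can therefore take $N$ so large that
$$8C'N^{-\delta}\le\exp(-\delta^{-2K-1}),\qquad \max\big(2,\ \log K,\ \log(8/\delta)\big)\le1/\delta.$$
We claim that $\rho_j\ge\exp(-\delta^{-2j-1})$ for $0\le j\le K$. This holds for $j=0$, since $\rho_0\ge1/K$. If it holds for $j-1$, then \eqref{rho} gives $\rho_j^\delta\ge\delta\rho_{j-1}/8$, and so
$$\log(1/\rho_j)\le\delta^{-1}\big(\log(8/\delta)+\delta^{-2j+1}\big)\le2\delta^{-2j}\le\delta^{-2j-1}.$$
The claim follows, and it contradicts $r_K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}(iii)]
We build a weight with long constant stretches. Set $n_1=0$ and $w(0)=1$. Suppose that $w$ has been defined on $\{0,\dots,n_i\}$, and put $a_i:=i\,(1+W(n_i+1))$. Choose $w_i\ge w(n_i)$ so large that $n_{i+1}:=\lceil a_iw_i\rceil$ is larger than $n_i$, and that $\varepsilon(m)m\le w_i$ for all $m\le n_{i+1}$. This is possible because $\max_{m\le N}\varepsilon(m)m=o(N)$. Then let $w(m):=w_i$ for $n_i<m\le n_{i+1}$. The resulting weight is nondecreasing and satisfies $w(m)\ge\varepsilon(m)m$ for all $m$.

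Suppose that the walk localizes, and apply Lemma \ref{chain} with $n=n_{i+1}$. For $r\le n$ we have $W(r)\le W(n_i+1)+r/w_i$. Thus \eqref{rec} gives
$$\frac{r_j}n\ge\frac{r_{j-1}}{4n}-\frac{w_i}n\big(C+W(n_i+1)\big)\ge\frac{r_{j-1}}{4n}-\frac{C+1}i.$$
It follows that $r_K/n\ge4^{-K}/K-K(C+1)/i$. This is positive for large $i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}(i)]
It suffices to show that $\kR$ is finite with positive probability, since this excludes almost sure recurrence. By Section \ref{known}, we may assume that $\sum_n1/w(n)=\infty$, and we only need to check \eqref{J}.

There is a $c>0$ such that $w(t)\ge ct$ for all real $t\ge0$. Hence $W(2t)\le W(t)+1/c$. Since $H(x)\le2W^{-1}(W(x)+1)$, we get
$$W(H(x))\le W(x)+C,\qquad\text{with }C:=1+1/c.$$
Let $f:=w\circ W^{-1}$, which is nondecreasing. The last display and the change of variables $u=W(x)$ show that the tail of the integral in \eqref{J} is at most
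$$\int^\infty\frac{f(u)}{f(2u-C)}\,du.$$
Now $W^{-1}(u)=\int_0^uf(v)\,dv$, so that
$$f(u+2/c)\ge c\,W^{-1}(u+2/c)\ge2f(u).$$
The integrand therefore decays exponentially, and \eqref{J} holds.
\end{proof}

\section{On the monotonicity assumption: proof of Theorem \ref{transient}}
In this section $w(1)=1/5$ and $w(n)=1$ for $n\ne1$, so that $1/w(n)=1+4\cdot\1\{n=1\}$. We sum the martingales $M_n(x)$ over $x$ and compute the mean contribution of each site. The argument resembles Zerner's computation of the drift used up by an excited random walk \cite{Z}.

Let $\qq$ be the law of the walk conditioned on $X_1=1$, and let $\sigma$ be the time of first return to $0$. Set $q_b:=\qq(\tau_b<\sigma)$ for $b\ge1$. This sequence is nonincreasing and $q_1=1$. We will use two observations, both valid for any $y\ge0$.
\begin{itemize}
\item[(A)] At time $\tau_y$, the walk jumps to the right with conditional probability $5/6$ if $y-1$ has been visited exactly once, and $1/2$ otherwise.
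\item[(B)] If it does jump to the right, then $y$ and $y+1$ have each been visited once, and no site beyond $y+1$ has been visited. So, until it returns to $y$, the walk evolves as a translate of the walk under $\qq$.
\end{itemize}

\begin{lem}\label{escape}
One has $\qq(\sigma=\infty)\ge1/24$.
\end{lem}

\begin{proof}
Fix $b\ge2$, and let $T:=\tau_b\wedge\sigma$. All transition probabilities are at least $1/6$, so $T$ has finite mean under $\qq$. The martingale $\sum_{x\ge1}M_n(x)$ vanishes at time $1$ and has bounded increments. Its value at time $T$ is
$$\sum_{k=1}^{T-1}\frac{X_{k+1}-X_k}{w(Z_k(X_{k+1}))}=X_T-1+4\sum_{y=0}^{b-1}e_y.$$
Here $e_y=0$ if $y$ is visited at most once up to time $T$. Otherwise $e_y=1$ or $e_y=-1$, according to whether the second visit to $y$ comes from $y-1$ or from $y+1$. Note that $e_0\le0$. Optional stopping thus gives
\begin{equation}\label{stop}
0\le bq_b-1+4\sum_{y=1}^{b-1}\E_\qq[e_y].
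\end{equation}

For $1\le y<b$, let $d_y:=(X_{\tau_y+1}-y)\1\{\tau_y<\sigma\}$ be the direction of the first step out of $y$. If $d_y=0$ then $e_y=0$, and if $d_y=-1$ then $e_y\le1$. If $d_y=1$, then $e_y=-1$ unless the walk reaches $b$ before returning to $y$, in which case $e_y=0$. By (B), it follows that
$$\E_\qq[e_y]\le-\E_\qq[d_y]+q_yq_{b-y}.$$
By (A),
$$\E_\qq[d_y]=\tfrac23\,\qq\big(\tau_y<\sigma,\ Z_{\tau_y}(y-1)=1\big).$$
The last probability equals $1$ for $y=1$. For $y\ge2$ it equals $\qq(d_{y-1}=1)$, which is at least $q_{y-1}/2$ by (A) again. In all cases $\E_\qq[d_y]\ge q_y/3$.

Put $\Sigma:=\sum_{y=1}^{b-1}q_y\ge1$. Since $(q_y)$ is nonincreasing and bounded by $1$,
$$bq_b-1\le\Sigma\qquad\text{and}\qquad\sum_{y=1}^{b-1}q_yq_{b-y}\le2q_{\lceil b/2\rceil}\Sigma.$$
Inserting these bounds in \eqref{stop}, we obtain
$$0\le\Big(1-\frac43+8q_{\lceil b/2\rceil}\Big)\Sigma.$$
Hence $q_{\lceil b/2\rceil}\ge1/24$, and the lemma follows by letting $b\to\infty$.
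\end{proof}

\noindent To conclude, fix $x\in\Z$, and let $F$ be the event that $x$ is visited finitely often. By (A), (B) and Lemma \ref{escape}, for every $y\ge\max(x,0)$ we have
$$\pp(F\mid\kF_{\tau_y})\ge1/48\qquad\text{on }\{\tau_y<\infty\}.$$
By L\'evy's zero-one law, $\pp(F\mid\kF_n)\to\1_F$ almost surely. Therefore $F$ holds almost surely on $\{\sup_nX_n=+\infty\}$, and by symmetry also on $\{\inf_nX_n=-\infty\}$. Since the transition probabilities are bounded below, one of these two events occurs almost surely. This proves Theorem \ref{transient}. \hfill$\square$

\begin{thebibliography}{Sch21}

\bibitem[ABO]{ABO} G. Amir, N. Berger and T. Orenshtein, Zero-one law for directional transience of one dimensional excited random walks, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016), 47--57.

\bibitem[AO]{AO} G. Amir and T. Orenshtein, Excited mob, \emph{Stochastic Process. Appl.} 126 (2016), 439--469.

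\bibitem[BSS]{BSS} A.-L. Basdevant, B. Schapira and A. Singh, Localization on 4 sites for vertex-reinforced random walks on $\Z$, \emph{Ann. Probab.} 42 (2014), 527--558.

\bibitem[BSS2]{BSS2} A.-L. Basdevant, B. Schapira and A. Singh, Localization of a vertex reinforced random walk on $\Z$ with sub-linear weight, \emph{Probab. Theory Related Fields} 159 (2014), 75--115.

\bibitem[CK]{CK} J. Chen and G. Kozma, Vertex-reinforced random walk on $\Z$ with sub-square-root weights is recurrent, \emph{C. R. Math. Acad. Sci. Paris} 352 (2014), 521--524.

\bibitem[CNV]{CNV} A. Collevecchio, T.-M. Nguyen and S. Volkov, Vertex-reinforced jump process on the integers with nonlinear reinforcement, arXiv:2004.05927.

\bibitem[Dav]{Dav} B. Davis, Reinforced random walk, \emph{Probab. Theory Related Fields} 84 (1990), 203--229.

\bibitem[HS]{HS} M. Holmes and T. S. Salisbury, A combinatorial result with applications to self-interacting random walks, \emph{J. Combin. Theory Ser. A} 119 (2012), 460--475.

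\bibitem[OS]{OS} T. Orenshtein and R. S. dos Santos, Zero-one law for directional transience of one-dimensional random walks in dynamic random environments, arXiv:1507.03617.

\bibitem[P]{P} R. Pemantle, Vertex-reinforced random walk, \emph{Probab. Theory Related Fields} 92 (1992), 117--136.

\bibitem[PV]{PV} R. Pemantle and S. Volkov, Vertex-reinforced random walk on $\Z$ has finite range, \emph{Ann. Probab.} 27 (1999), 1368--1388.

\bibitem[Sch12]{Sch12} B. Schapira, A 0-1 law for vertex-reinforced random walks on $\Z$ with weight of order $k^\alpha$, $\alpha<1/2$, \emph{Electron. Commun. Probab.} 17 (2012), no. 22, 1--8.

\bibitem[Sch21]{Sch21} B. Schapira, Localization on 5 sites for vertex reinforced random walks: towards a characterization, \emph{Ann. Appl. Probab.} 31 (2021), 1774--1786.

\bibitem[S]{S} A. Singh, Recurrence for vertex-reinforced random walks on $\Z$ with weak reinforcements, \emph{Electron. Commun. Probab.} 19 (2014), 1--6.

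\bibitem[T1]{T1} P. Tarr\`es, Vertex-reinforced random walk on $\Z$ eventually gets stuck on five points, \emph{Ann. Probab.} 32 (2004), 2650--2701.

\bibitem[T2]{T2} P. Tarr\`es, Localization of reinforced random walks, arXiv:1103.5536.

\bibitem[V]{V} S. Volkov, Phase transition in vertex-reinforced random walks on $\Z$ with non-linear reinforcement, \emph{J. Theoret. Probab.} 19 (2006), 691--700.

\bibitem[Z]{Z} M. P. W. Zerner, Multi-excited random walks on integers, \emph{Probab. Theory Related Fields} 133 (2005), 98--122.

\end{thebibliography}

\end{document}
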